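# Irreducibility of the energy representation in dimension two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a compact semisimple Lie group. We prove that the energy representation of $C_c^\infty(M,G)$ is irreducible for every surface $M$, with no restriction on the coupling. This was stated by Gelfand, Graev and Vershik in 1977, but has been proved only under a largeness condition on the roots. We show that the von Neumann algebra of the representation contains the whole Heisenberg group of $\mathfrak g$-valued 1-forms. The proof works in every dimension $\ge2$ and allows complex, degenerate and merely integrable coefficients. As an application, every integral Kac–Moody cocycle of finite mass on a closed manifold is realized by a continuum of irreducible projective unitary representations.

## 1. Introduction

### The representations

Let $M$ be a second countable manifold without boundary, of dimension $n$, with a Riemannian metric $\gamma$. Let $G$ be a nontrivial compact connected semisimple Lie group. Fix any invariant inner product $(\,,)$ on its Lie algebra $\mathfrak g$, and put $\mathcal G(M)=C_c^\infty(M,G)$. Inner products are extended to complexifications as Hermitian forms, antilinear in the first variable.

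A *coefficient* is a measurable field $q$ of positive semidefinite Hermitian forms on $T^*M\otimes\mathbb C$ whose norm is locally integrable. We identify coefficients that agree almost everywhere. Let $\mathcal B$ be the space of bounded, measurable, compactly supported $\mathfrak g_{\mathbb C}$-valued 1-forms. Using components in an orthonormal basis of $\mathfrak g$, set
$$\langle b,c\rangle_q=\sum_a\int_M q(b^a,c^a)\,d\mathrm{vol}.$$
Let $H_q$ be the Hausdorff completion of $\mathcal B$, and let $\mathcal F_q$ be its symmetric Fock space. With $W$ the Weyl operators and $\Gamma$ second quantization, define
$$U_q(\psi)=W(d\psi\,\psi^{-1})\,\Gamma(\operatorname{Ad}\psi),\qquad \psi\in\mathcal G(M). \tag{1}$$
This is a projective unitary representation:
$$U_q(\psi_1)U_q(\psi_2)=e^{-i\operatorname{Im}\langle\psi_1^{-1}d\psi_1,\;d\psi_2\,\psi_2^{-1}\rangle_q}\,U_q(\psi_1\psi_2). \tag{2}$$
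For $q=\tau\gamma$, with $\tau$ a smooth positive weight, it is an ordinary representation, called the *energy representation*.

### Previous results

The energy representation goes back to Ismagilov [Is1], Gelfand, Graev and Vershik [GGV1], and Albeverio and Høegh-Krohn [AH].

- Irreducibility for all $n\ge2$ was stated in [GGV1], but the proof had gaps. The same authors returned to the case $n\ge4$ in [GGV2].
- Albeverio, Høegh-Krohn and Testard [AHT] proved irreducibility for $n\ge3$, and for $n=2$ when the roots of $\mathfrak g$ are long enough relative to the weight. They also showed that it fails in dimension one.
- Wallach [Wa] weakened the condition for $n=2$, without removing it, and proved inequivalence theorems. This is the best previous result that we know.
- With no condition on the roots, Driver and Hall [DH] showed that there is no nonzero fixed vector. Ando [An] showed that the commutant contains no nonscalar finite linear combination of operators $W(b)\Gamma(A)$.
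- A proof for compact $M$ proposed in [Sh] contains an error, found by Hasebe [Ha]. Both [Ha] and [An] record the two-dimensional problem as unsettled.

The earlier irreducibility proofs rest on the mutual singularity of certain spectral measures built from Gaussian measures. In dimension two, this is where the condition on the roots enters.

### New results

Two projective representations are *equivalent* if a unitary operator intertwines them up to phases.

**Theorem A.** *Let $n\ge2$. Then $U_q$ is irreducible for every coefficient $q$, and $U_q$ is equivalent to $U_{q'}$ only if $q=q'$. In particular, the energy representation over a surface is irreducible for every metric, every weight and every invariant inner product on $\mathfrak g$.*

This is the case $Z=\emptyset$, with $V$ and $V'$ trivial, of the following theorem.

**Theorem B.** *Let $n\ge2$, and let $Z\subset M$ be a closed set of measure zero. Let $V,V'$ be nonzero projective unitary representations of $\mathcal G(M)$ in which $\mathcal G(M\setminus Z)$ acts by scalars.*

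*(a) The bounded operators commuting with $U_q\otimes V$ are exactly the operators $1\otimes T_0$, with $T_0$ commuting with $V$.*

*(b) $U_q\otimes V$ and $U_{q'}\otimes V'$ are equivalent if and only if $q=q'$ and $V$ is equivalent to $V'$.*

Rough complex coefficients are needed for our application to central extensions. Suppose that $M$ is closed and connected and that $G$ is simple and simply connected. Normalize $(\,,)$ so that short coroots have squared length $2$. Every continuous 2-cocycle of $C^\infty(M,\mathfrak g)$ is cohomologous to
$$\omega_\theta(f,g)=\frac1{2\pi}\,\theta\big((f,dg)\big)$$
for some closed 1-current $\theta$ [PS, §4.2]. The current has *finite mass* if $|\theta(\alpha)|\le C\sup|\alpha|$. Examples are loops, and $\alpha\mapsto\int_M\Omega\wedge\alpha$ for a closed $(n-1)$-form $\Omega$ on an oriented $M$.

**Theorem C.** *In this setting let $n\ge2$, and let $\theta$ be a closed 1-current of finite mass. Then $\omega_\theta$ is the cocycle of a smooth irreducible projective unitary representation of $C^\infty(M,G)$ if and only if $[\theta]\in H_1(M;\mathbb R)$ is integral. In that case there is a continuum of pairwise inequivalent such representations.*

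The necessity of integrality is known [PS, MN]. The new part is the irreducible realization of all these cocycles. By contrast, Janssens and Neeb [JN3] show that representations of positive energy for a flow without fixed points only yield currents supported on finitely many circles. We do not treat currents of infinite mass.

Projective modifications of the energy representation were considered by Ismagilov [Is2, §§15, 17]; we rely on [JN1] for this attribution. We claim no novelty for the construction (1).

### The method

In handling the factor $V$ in Theorems B and C, we follow the scheme by which Gomi [Go] classified representations of smooth Deligne cohomology groups, extending the treatment of loop groups in [PS]. There, Hodge theory separates a Heisenberg group of differential forms from a topological part. The Heisenberg group acts irreducibly on Fock space, so Schur's lemma confines every intertwiner to the topological factor [Go, Propositions 5.1 and 6.9]. Theorem B is the nonabelian counterpart of this reduction, and Theorem C combines it with a Hodge splitting of the cocycle.

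The obstacle is that the Heisenberg group is no longer a subgroup. In (1), each translation comes with a rotation. Our new step recovers the pure translations as weak limits of quadratic expressions in the generators of $\mathcal G(M)$, localized at a scale $\varepsilon$, in the spirit of an operator product expansion. The error term has squared norm $O(\varepsilon^{n-2})$. For $n=2$ this gives only boundedness. However, the error concentrates on the diagonal of $M\times M$, so it tends weakly to zero, and that is enough to determine the intertwiners.

## 2. Fock space preliminaries

Write $H=H_q$ and $\mathcal F=\mathcal F_q$. The exponential vectors $e(k)=\bigoplus_j k^{\otimes j}/\sqrt{j!}$, for $k\in\mathcal B$, span a dense subspace of $\mathcal F$. We have
$$W(b)e(k)=e^{-\|b\|^2/2-\langle b,k\rangle}e(k+b),\qquad \Gamma(A)e(k)=e(Ak),$$
$$W(b)W(c)=e^{-i\operatorname{Im}\langle b,c\rangle}W(b+c). \tag{3}$$
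We use the standard facts that $b\mapsto W(b)$ is strongly continuous and that $W(H)$ acts irreducibly on $\mathcal F$ [BR, Proposition 5.2.4]. Primes denote the corresponding objects for a second coefficient $q'$.

**Lemma 1.** *Let $T:\mathcal F\to\mathcal F'$ be bounded and nonzero, with $TW(b)=W'(b)T$ for all $b\in\mathcal B$. Then $q=q'$ and $T$ is a scalar.*

*Proof.* Apply (3) to $tb$ and $c$ for all real $t$. Since $T\ne0$, we get $\operatorname{Im}\langle b,c\rangle_q=\operatorname{Im}\langle b,c\rangle_{q'}$. Replacing $c$ by $ic$ shows that the two inner products agree on $\mathcal B$. Testing on forms $1_E\,dx^j\,\xi$ in charts gives $q=q'$. By density and continuity, $T$ commutes with $W(H)$, so it is a scalar. ∎

### Generators

The map $e:H\to\mathcal F$ is entire. Its derivative at $k$ in the direction $h$ is $a^*(h)e(k)$, where $a^*(h)$ is the creation operator. For fixed $k$, the maps
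$$h\mapsto a^*(h)e(k),\qquad h_1\otimes h_2\mapsto a^*(h_1)a^*(h_2)e(k) \tag{4}$$
are bounded on $H$ and on the Hilbert tensor product $H\otimes H$, respectively. Indeed, symmetrization is a contraction, so their squared norms are at most $\sum_j(j+1)(j+2)\|k\|^{2j}/j!$.

Let $\mathcal D$ be the span of the vectors $a^*(h_1)\cdots a^*(h_j)e(k)$, with $j\ge0$ and $h_i,k\in\mathcal B$. A *pair* is an element $p=(b,f)$ of $\mathcal B\times C_c^\infty(M,\mathfrak g)$. Put
$$E_t(p)=W(tb)\,\Gamma(e^{t\operatorname{ad}f}).$$
For a real function $u\in C_c^\infty(M)$ and $\xi\in\mathfrak g$, we have
$$E_t(du\,\xi,\,u\xi)=U_q(\exp tu\xi),\qquad E_t(b,0)=W(tb). \tag{5}$$

The operator $\operatorname{ad}f$ is bounded and skew-adjoint on $H$, so $E_t(p)e(k)$ is jointly smooth in $(t,k)$. Hence $X(p)=\frac{d}{dt}\big|_{t=0}E_t(p)$ is defined on $\mathcal D$, and
$$X(b,f)e(k)=\big(a^*(b+[f,k])-\langle b,k\rangle\big)e(k). \tag{6}$$
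Differentiating (6) in $k$ gives the action of $X(b,f)$ on all of $\mathcal D$ and shows that it preserves $\mathcal D$.

For two pairs $(b,f)$ and $(c,g)$, and for $k\in\mathcal B$, put
$$\tilde b=b+[f,k],\qquad \tilde c=c+[g,k],\qquad
P=\big(a^*(\tilde b)-\langle b,k\rangle\big)\big(a^*(\tilde c)-\langle c,k\rangle\big).$$
Formula (6) and its derivative in the direction $\tilde c$ give
$$X(b,f)X(c,g)e(k)=\big(P+a^*([f,\tilde c])-\langle b,\tilde c\rangle\big)e(k). \tag{7}$$

Define $\Phi(m)=-iX(m i,0)$ for $m\in\mathcal B$, so that
$$\Phi(m)e(k)=\big(a^*(m)+\langle m,k\rangle\big)e(k).$$
Add (7) to the same formula with the two pairs exchanged, and use skew-adjointness of $\operatorname{ad}f$ and $\operatorname{ad}g$. This gives the anticommutator:
$$
\begin{aligned}
\{X(b,f),X(c,g)\}\,e(k)=\Big(&\Phi\big([f,c]+[g,b]\big)+2P-2\operatorname{Re}\langle b,c\rangle\\
&+a^*\big([f,[g,k]]+[g,[f,k]]\big)\Big)e(k).
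\end{aligned}\tag{8}
$$

### Intertwiners

Fix a bounded operator $T:\mathcal F\to\mathcal F'$. We say that $T$ *respects* $p$ if $TE_t(p)=E_t'(p)T$ for all real $t$. In that case $\langle E_t'(p)\phi',TE_t(p)\phi\rangle$ is constant in $t$, so
$$\langle\phi',TX(p)\phi\rangle=-\langle X'(p)\phi',T\phi\rangle\qquad(\phi\in\mathcal D,\ \phi'\in\mathcal D'). \tag{9}$$
We do not assume that $T$ maps $\mathcal D$ into $\mathcal D'$. If $T$ respects $p_1$ and $p_2$, two applications of (9) give
$$\langle\phi',T\{X(p_1),X(p_2)\}\phi\rangle=\langle\{X'(p_1),X'(p_2)\}\phi',T\phi\rangle. \tag{10}$$

Let
$$N=\{b\in\mathcal B: T\text{ respects }(b,0)\}.$$

**Lemma 2.** *For $m\in\mathcal B$, we have $im\in N$ if and only if*
$$\langle e'(l),T\Phi(m)e(k)\rangle=\langle\Phi'(m)e'(l),Te(k)\rangle\quad\text{for all }k,l\in\mathcal B. \tag{11}$$
*Consequently $N$ is a real subspace of $\mathcal B$, closed for the seminorm $\|\cdot\|_q+\|\cdot\|_{q'}$.*

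*Proof.* Equation (11) is (9) for $p=(im,0)$ and exponential vectors, so it is necessary.

Conversely, assume (11). The operators $W(itm)$ and $W'(itm)$ send exponential vectors of elements of $\mathcal B$ to multiples of such vectors. Hence (11) says that
$$\langle W'(itm)e'(l),\,TW(itm)e(k)\rangle$$
has zero derivative at every $t$. Therefore $W'(itm)^*TW(itm)=T$.

Finally, both sides of (11) are real-linear and continuous in $m$. ∎

## 3. Recovering the Heisenberg group

Let $\Sigma\subset\mathfrak g$ be the union of all subalgebras isomorphic to $\mathfrak{su}(2)$. The root subalgebras show that $\Sigma$ spans $\mathfrak g$. Each such subalgebra is $\mathbb R^3$ with the cross product and a multiple of the Euclidean inner product. This gives two facts.

- **(S1)** Every $\zeta\in\Sigma$ equals $[\xi,\eta]$ for some orthogonal $\xi,\eta\in\Sigma$.
- **(S2)** For every $\xi\in\Sigma$ there is $\kappa\in\mathfrak g$ with $e^{\operatorname{ad}\kappa}\xi=-\xi$.

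**Proposition 3.** *Let $n\ge2$, and let $Z$ be a closed set of measure zero. Suppose that $T:\mathcal F_q\to\mathcal F_{q'}$ is bounded and that*
$$TU_q(\exp u\xi)=U_{q'}(\exp u\xi)T$$
*for all real $u\in C_c^\infty(M\setminus Z)$ and all $\xi\in\Sigma$. Then $TW(b)=W'(b)T$ for every $b\in\mathcal B$.*

By (5), $T$ respects all the corresponding pairs $(du\,\xi,u\xi)$. We must prove that $N=\mathcal B$.

### The grid

Fix a coordinate chart $O\subset M\setminus Z$, regarded as an open subset of $\mathbb R^n$. Let $\mathcal B(O)$ consist of the elements of $\mathcal B$ with compact support in $O$, and let $\mathcal B_{\mathbb R}(O)$ consist of the $\mathfrak g$-valued ones. Choose a locally integrable function $w\ge1$ on $O$ such that
$$\|b\|_q^2+\|b\|_{q'}^2\le\int_O|b|^2w\,dx\qquad(b\in\mathcal B(O)). \tag{12}$$
For the classical energy representation and a small chart, $w$ may be taken constant.

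Fix a real $\rho\in C_c^\infty(O)$. Choose real $u,\chi\in C_c^\infty((-1,1)^n)$ such that
$$u\ge0,\qquad \sum_{\nu\in\mathbb Z^n}u(x-\nu)=1,\qquad \chi=1\text{ near }\operatorname{supp}u.$$
For small $\varepsilon>0$, let $z$ range over $\varepsilon\mathbb Z^n\cap\operatorname{supp}\rho$, and put
$$Q_z=z+(-\varepsilon,\varepsilon)^n,\qquad u_z(x)=u\Big(\frac{x-z}\varepsilon\Big),\qquad\chi_z(x)=\chi\Big(\frac{x-z}\varepsilon\Big),$$
$$w_z=\frac1{|Q_z|}\int_{Q_z}w\,dx,\qquad r_z=\frac{\rho(z)}{w_z}.$$
Below, $C$ denotes constants independent of $\varepsilon$ and $z$, and all limits are taken as $\varepsilon\to0$.

There are $O(\varepsilon^{-n})$ cubes, all inside a fixed compact set $K\subset O$. According to the value of $z/\varepsilon$ modulo $2$, they fall into $2^n$ families of pairwise disjoint cubes. In particular,
$$|r_z|\le|r_z|w_z\le C,\qquad \sum_z\varepsilon^nw_z\le\int_Kw\,dx. \tag{13}$$

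The functions $R_\varepsilon=\sum_zr_zu_z$ are uniformly bounded and supported in $K$. At a Lebesgue point $x$ of $w$, we have $w_z\to w(x)$ uniformly over the cubes containing $x$. Thus $R_\varepsilon\to\rho/w$ almost everywhere. By dominated convergence,
$$R_\varepsilon\to\rho/w\quad\text{in }L^2(O,w\,dx). \tag{14}$$

### The limit lemma

**Lemma 4.** *Let $\xi,\eta\in\Sigma$ be orthogonal. For each $\varepsilon$ and $z$, let $\alpha_z$ be a measurable complex 1-form and $v_z$ a smooth real function, both vanishing outside $Q_z$, with*
$$|\alpha_z|\le C,\qquad|v_z|\le C\varepsilon.$$
*Suppose that $T$ respects every pair $(\alpha_z\eta,v_z\eta)$. Suppose also that*
$$m_\varepsilon=\sum_zr_z\,(u_z\alpha_z-v_z\,du_z)\,[\xi,\eta]$$
*converges weakly to some $m\in\mathcal B$, in both $H_q$ and $H_{q'}$. Then $im\in N$.*

*Proof.* Put $(b_z,f_z)=(du_z\,\xi,u_z\xi)$ and $(c_z,g_z)=(\alpha_z\eta,v_z\eta)$. Consider the finite sum
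$$Y_\varepsilon=\sum_zr_z\,\{X(b_z,f_z),X(c_z,g_z)\}.$$
We claim that, for each fixed $k\in\mathcal B$,
$$Y_\varepsilon e(k)\to\Phi(m)e(k)\quad\text{weakly in }\mathcal F. \tag{15}$$
We examine the four terms of (8). Constants may depend on $k$.

*The linear term.* We have $\sum_zr_z([f_z,c_z]+[g_z,b_z])=m_\varepsilon$. By (4), $\Phi(m_\varepsilon)e(k)$ converges weakly to $\Phi(m)e(k)$.

*The scalar term.* Each $\langle b_z,c_z\rangle$ vanishes, because $(\xi,\eta)=0$.

*The double brackets.* The form
$$\sum_zr_z\big([f_z,[g_z,k]]+[g_z,[f_z,k]]\big)$$
is supported in $K$ and bounded pointwise by $C\varepsilon$. By (12) and (4), its contribution tends to zero in norm.

*The term $P$.* Expand $\sum_zr_zP_ze(k)$ into four sums. Each is the image, under a fixed bounded linear map, of a tensor
$$\Theta_\varepsilon=\sum_zr_z\,y_z\otimes y_z',$$
where $y_z$ is $b_z$ or $\tilde b_z$, and $y'_z$ is $c_z$ or $\tilde c_z$. A factor that is paired with $k$ is regarded as an element of the conjugate Hilbert space $\overline H$; this does not affect the estimates below. The bounded maps are built from (4) and contraction with $k$. It therefore suffices to show that $\Theta_\varepsilon\to0$ weakly.

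Both $y_z$ and $y_z'$ vanish outside $Q_z$, and pointwise $|y_z|\le C/\varepsilon$ and $|y'_z|\le C$. By (12),
$$\|y_z\|^2\le C\varepsilon^{n-2}w_z,\qquad\|y_z'\|^2\le C\varepsilon^nw_z.$$
Forms carried by disjoint cubes are orthogonal. Splitting the sum into the $2^n$ families and using (13), we get
$$\|\Theta_\varepsilon\|^2\le2^n\sum_zr_z^2\|y_z\|^2\|y_z'\|^2\le C\varepsilon^{-n}\varepsilon^{2n-2}=C\varepsilon^{n-2}. \tag{16}$$
Since $n\ge2$, the tensors $\Theta_\varepsilon$ are bounded.

Now fix $l,l'\in\mathcal B$. Then
$$|\langle l,y_z\rangle|\le\|1_{Q_z}l\|\,\|y_z\|\le C\varepsilon^{n-1}w_z,\qquad|\langle l',y_z'\rangle|\le C\varepsilon^nw_z.$$
By (13),
$$|\langle l\otimes l',\Theta_\varepsilon\rangle|\le C\varepsilon^{n-1}\sum_z\varepsilon^nw_z\le C\varepsilon^{n-1}\to0.$$
The tensors $l\otimes l'$ span a dense subspace. Together with (16), this shows that $\Theta_\varepsilon\to0$ weakly, and (15) follows.

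The same argument proves (15) for $q'$. Since $T$ respects all the pairs involved, (10) gives
$$\langle e'(l),TY_\varepsilon e(k)\rangle=\langle Y_\varepsilon'e'(l),Te(k)\rangle.$$
Each side pairs a weakly convergent family with a fixed vector, namely $T^*e'(l)$ or $Te(k)$. Passing to the limit gives (11). By Lemma 2, $im\in N$. ∎

### Proof of Proposition 3

Fix $\zeta\in\Sigma$ and $j\in\{1,\dots,n\}$. Write $\zeta=[\xi,\eta]$ as in (S1), and put
$$h=\frac\rho w\,dx^j\,\zeta\in\mathcal B_{\mathbb R}(O).$$
Division by $w$ is an isometry from $L^2(O,w^{-1}dx)$ onto $L^2(O,w\,dx)$, and $C_c^\infty(O)$ is dense in the first space. Hence, as $\rho$, $j$ and $\zeta$ vary, the real span of the forms $h$ is dense in $\mathcal B_{\mathbb R}(O)$ for the norm on the right of (12).

**Step 1: imaginary forms.** Take
$$v_z=(x^j-z^j)\chi_z,\qquad\alpha_z=dv_z.$$
These satisfy the bounds in Lemma 4, and $T$ respects $(dv_z\,\eta,v_z\eta)$ by hypothesis. Since $u_z\,dv_z=u_z\,dx^j$, we have
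$$m_\varepsilon=(2R_\varepsilon\,dx^j-ds_\varepsilon)\,\zeta,\qquad s_\varepsilon=\sum_zr_zu_zv_z.$$

The functions $s_\varepsilon$ are supported in $K$, with $|s_\varepsilon|\le C\varepsilon$ and $|ds_\varepsilon|\le C$. Thus $ds_\varepsilon\to0$ as distributions, and hence in the weak-* topology of $L^\infty$. For $l\in\mathcal B$, the pairing $\langle l,ds_\varepsilon\,\zeta\rangle_q$ integrates $ds_\varepsilon$ against a fixed integrable vector field on $K$, so it tends to zero. The norms $\|ds_\varepsilon\,\zeta\|_q$ are bounded by (12). Therefore $ds_\varepsilon\,\zeta\to0$ weakly in $H_q$, and likewise in $H_{q'}$.

By (14), $m_\varepsilon\to2h$ weakly in both spaces. Lemma 4 gives $2ih\in N$. By density and Lemma 2,
$$i\mathcal B_{\mathbb R}(O)\subset N.$$

**Step 2: real forms.** Take
$$v_z=0,\qquad\alpha_z=i\chi_z\,dx^j.$$
By Step 1, $T$ respects $(\alpha_z\eta,0)$. Now $m_\varepsilon=iR_\varepsilon\,dx^j\,\zeta$, which converges to $ih$ by (14). Lemma 4 gives $-h\in N$. Hence $\mathcal B_{\mathbb R}(O)\subset N$, and so $\mathcal B(O)\subset N$.

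**Step 3: all forms.** The chart $O\subset M\setminus Z$ was arbitrary. By a partition of unity, $N$ contains every element of $\mathcal B$ with compact support in $M\setminus Z$. These elements are dense in $\mathcal B$ for $\|\cdot\|_q+\|\cdot\|_{q'}$, by dominated convergence, because $Z$ has measure zero. Thus $N=\mathcal B$. ∎

## 4. Proof of Theorems A and B

Let $\mathcal K,\mathcal K'$ be the spaces of $V,V'$. For a bounded operator $T:\mathcal F_q\otimes\mathcal K\to\mathcal F_{q'}\otimes\mathcal K'$, define its *slices* $T_{y',y}:\mathcal F_q\to\mathcal F_{q'}$ by
$$\langle\phi',T_{y',y}\phi\rangle=\langle\phi'\otimes y',T(\phi\otimes y)\rangle.$$
If $q=q'$ and every slice is a scalar, these scalars define a bounded sesquilinear form in $(y',y)$. Then $T=1\otimes T_0$ for a bounded operator $T_0$.

**Part (a).** Let $T$ commute with $U_q\otimes V$. Then it commutes with $U_q(\psi)\otimes1$ for all $\psi\in\mathcal G(M\setminus Z)$. By Proposition 3 and Lemma 1, each slice is a scalar, so $T=1\otimes T_0$. Such an operator commutes with $U_q\otimes V$ exactly when $T_0$ commutes with $V$.

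**Part (b).** Sufficiency is clear. Conversely, let $T$ be a unitary equivalence. For $\psi\in\mathcal G(M\setminus Z)$ there is a phase $\lambda(\psi)$ with
$$T(U_q(\psi)\otimes1)T^{-1}=\lambda(\psi)\,U_{q'}(\psi)\otimes1.$$

We first show that the relevant phases are trivial. Let $\psi_t=\exp(tu\xi)$, where $u\in C_c^\infty(M\setminus Z)$ is real and $\xi\in\Sigma$. By (2), $U_q(\psi_t)$ and $U_{q'}(\psi_t)$ are one-parameter groups. Hence $t\mapsto\lambda(\psi_t)$ is a homomorphism.

Choose $\kappa$ as in (S2), and a real $\tilde u\in C_c^\infty(M\setminus Z)$ equal to $1$ near $\operatorname{supp}u$. Put $\varphi=\exp(\tilde u\kappa)$. Then $\varphi\psi_t=\psi_{-t}\varphi$, and $d\varphi$ and $d\psi_t$ have disjoint supports. By (2),
$$U_q(\varphi)U_q(\psi_t)U_q(\varphi)^{-1}=U_q(\psi_{-t}),$$
and the same holds for $q'$. It follows that $\lambda(\psi_t)=\lambda(\psi_{-t})$. Thus $\lambda(\psi_{2t})=1$ for all $t$.

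Every slice of $T$ now satisfies the hypothesis of Proposition 3, and some slice is nonzero. Lemma 1 gives $q=q'$ and shows that all slices are scalars. Hence $T=1\otimes T_0$, and $T_0$ is an equivalence between $V$ and $V'$. This proves Theorem B, and with it Theorem A. ∎

The assumption $n\ge2$ was used only in Lemma 4. For $n=1$ the bound (16) diverges, in agreement with the reducibility found in [AHT].

**Corollary 5.** *Let $n\ge2$.*

*(i) For an open set $O\subset M$, let $H(O)\subset H_q$ be the subspace of forms vanishing outside $O$. Then $U_q(\mathcal G(O))$ generates the von Neumann algebra $B(\mathcal F(H(O)))\otimes1$ on $\mathcal F_q=\mathcal F(H(O))\otimes\mathcal F(H(O)^\perp)$.*

*(ii) Take any principal $G$-bundle over $M$ with a smooth connection $\nabla$. Define $U_q$ on its compactly supported gauge transformations by (1), using forms with values in the adjoint bundle and $(\nabla\psi)\psi^{-1}$ in place of $d\psi\,\psi^{-1}$. This representation is irreducible.*

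*(iii) For every $\sigma>0$, the action $A\mapsto\operatorname{Ad}_\psi A+d\psi\,\psi^{-1}$ of $\mathcal G(M)$ on $\mathfrak g$-valued white-noise 1-forms of variance $\sigma^2$ is ergodic.*

*Proof.* (i) For $\psi\in\mathcal G(O)$ we have $U_q(\psi)=U_{q|O}(\psi)\otimes1$. Apply Theorem A to $O$.

(ii) Cover $M$ by relatively compact trivializing sets $O$ on which $\nabla=d+A$ with $A$ bounded. For $\psi$ supported in $O$,
$$(\nabla\psi)\psi^{-1}=d\psi\,\psi^{-1}+A-\operatorname{Ad}_\psi A.$$
Up to phases, the representation of $\mathcal G(O)$ is therefore the untwisted one conjugated by $W(1_OA)$. By (i), the algebra it generates contains $W(H(O))$. A partition of unity and (3) then give all the Weyl operators, which act irreducibly.

(iii) The action preserves the Gaussian measure class, by the Cameron–Martin theorem. Under the Wiener–Itô–Segal isomorphism, its unitary representation on $L^2$ is $U_q$ with $q=\gamma/(4\sigma^2)$. Multiplication by the indicator of an invariant set commutes with this representation, so it is $0$ or $1$. ∎

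## 5. Proof of Theorem C

A projective unitary representation $\pi$ is *smooth* if the rays with smooth orbit maps are dense. By [JN2, §4], it then lifts to a smooth unitary representation of a central Lie group extension by the circle. It *has cocycle* $\omega$ if, for some continuous linear splitting of the Lie algebra extension,
$$[d\pi(f),d\pi(g)]=d\pi([f,g])+i\omega(f,g).$$
Tensor products and pullbacks along smooth homomorphisms preserve smoothness. Under these operations cocycles add and pull back, respectively.

We use two known facts about $LG=C^\infty(S^1,G)$ and its cocycle $\omega_{S^1}(f,g)=\frac1{2\pi}\int_{S^1}(f,dg)$.

- **(L1)** If $\ell\,\omega_{S^1}$ is the cocycle of a central Lie group extension of $LG$ by the circle, then $\ell\in\mathbb Z$ [PS, Theorem 4.4.1].
- **(L2)** $LG$ has a smooth irreducible projective unitary representation with cocycle $\omega_{S^1}$. It is the basic representation or its conjugate, according to sign conventions. See [PS], and [Ze] for smoothness.

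### Necessity

Let $\varphi:M\to\mathbb R/\mathbb Z$ be smooth. Composition with $\varphi$ is a smooth homomorphism $LG\to\mathcal G(M)$. It pulls $\omega_\theta$ back to $\ell\,\omega_{S^1}$, where $\ell=\theta(\varphi^*dt)$. By (L1), $\ell$ is an integer. Every class in $H^1(M;\mathbb Z)$ has the form $[\varphi^*dt]$, so $[\theta]$ is integral.

### Sufficiency

**The topological factor.** Represent $[\theta]$ by a finite, possibly empty, union $Z$ of disjoint oriented embedded circles. This is possible by general position, after resolving crossings if $n=2$. Let $\theta_0$ be the current of integration over $Z$.

The restriction map $\mathcal G(M)\to C^\infty(Z,G)$ is onto. Indeed, the target is connected and is generated by exponentials, and $\mathfrak g$-valued functions extend from $Z$ to $M$. Take the representation (L2) on each circle, form the outer tensor product, and pull it back to $\mathcal G(M)$. This gives a smooth irreducible projective representation $V$ with cocycle $\omega_{\theta_0}$, in which $\mathcal G(M\setminus Z)$ acts by scalars.

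**The exact part.** We claim that there is an integrable real bivector field $S$ such that
$$(\theta-\theta_0)(\alpha)=\int_MS(d\alpha)\,d\mathrm{vol} \tag{17}$$
for every smooth 1-form $\alpha$.

Let $\mathsf G$ be the Green operator of the Hodge Laplacian. The current $\theta-\theta_0$ vanishes on closed forms, so the Hodge decomposition gives
$$(\theta-\theta_0)(\alpha)=(\theta-\theta_0)(d^*\mathsf G\,d\alpha).$$
The operator $d^*\mathsf G$ is pseudodifferential of order $-1$. Its kernel is therefore bounded by $C\operatorname{dist}(x,y)^{1-n}$, whose integral in $y$ is bounded uniformly in $x$. Since $\theta-\theta_0$ has finite mass, it is a finite vector-valued measure. Integrate the kernel in $x$ against this measure. By Fubini's theorem, the result is a field $S\in L^1$ satisfying (17).

**The Fock factor.** For a constant $\tau>0$, define on complex covectors
$$q_\tau(\alpha,\beta)=\Big(\tau+\frac{|S|}{4\pi}\Big)\gamma(\alpha,\beta)-\frac i{4\pi}\,S(\bar\alpha\wedge\beta).$$
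This field of forms is Hermitian and integrable. It is positive, because for $\alpha=\alpha_1+i\alpha_2$ with $\alpha_1,\alpha_2$ real,
$$|S(\bar\alpha\wedge\alpha)|=2|S(\alpha_1\wedge\alpha_2)|\le|S|\,|\alpha|^2.$$
So $q_\tau$ is a coefficient.

The map $\psi\mapsto(d\psi\,\psi^{-1},\operatorname{Ad}\psi)$ is smooth into $H_{q_\tau}\times B(H_{q_\tau})$. Hence the multiplier in (2) and the orbit maps of vectors in $\mathcal D$ are smooth. Thus $U_{q_\tau}$ is smooth, with derived operators $X(df,f)$. Antisymmetrizing (7) gives
$$[X(df,f),X(dg,g)]=X\big(d[f,g],[f,g]\big)-2i\operatorname{Im}\langle df,dg\rangle_{q_\tau}.$$
By (17),
$$-2\operatorname{Im}\langle df,dg\rangle_{q_\tau}=\frac1{2\pi}\int_MS\big(d(f,dg)\big)\,d\mathrm{vol}=\omega_{\theta-\theta_0}(f,g).$$

Therefore $U_{q_\tau}\otimes V$ is smooth and has cocycle $\omega_\theta$. It is irreducible by Theorem B(a). Different values of $\tau$ give inequivalent representations by Theorem B(b). ∎

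**Example.** On $M=\mathbb R^2/\mathbb Z^2$, consider the translation-invariant cocycles
$$\frac1{2\pi}\int_M\big(f,\;k_1\partial_xg+k_2\partial_yg\big)\,dx\,dy.$$
The double loop group has a smooth irreducible projective unitary representation with this cocycle exactly when $(k_1,k_2)\in\mathbb Z^2$. For $(k_1,k_2)=(1,0)$, one may take $Z=\{y=0\}$ and $S=(y-\tfrac12)\,\partial_x\wedge\partial_y$ for $0<y<1$.
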